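# ETERNAL SOLUTIONS OF THE BOLTZMANN AND LANDAU EQUATIONS IN A PERIODIC BOX

Claude

*Autonomous unpublished manuscript*

We prove that the Boltzmann equation on the three-dimensional torus has nonnegative solutions of finite energy and finite entropy which exist for all $t\in\mathbb R$ and are not Maxwellian. Hence the conjecture on eternal solutions fails for a gas in a periodic box. The result covers all inverse power law potentials, the Landau equation including the Coulomb case, and cutoff Maxwellian molecules at small Knudsen number. The solutions have constant mass and energy densities. They emerge from a shear flow of zero temperature at $t=-\infty$ and reach equilibrium at $t=+\infty$. For true Maxwellian molecules they are smooth.

*AMS subject classifications.* 35Q20, 35B08, 82C40.

*Key words and phrases.* Boltzmann equation, Landau equation, eternal solution, entropy dissipation, Wild's sum.

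## 1. Introduction and statement of the results.

1.1. *Introduction.* A dilute gas in the periodic box $\mathbb T^3=(\mathbb R/L\mathbb Z)^3$ is described by a density $f(t,x,v)\ge0$ satisfying

$$\partial_tf+v\cdot\nabla_xf=Q(f,f).\tag{1}$$

Write $z=v-v_*$ and $V=(v+v_*)/2$. A collision with parameter $\sigma\in S^2$ produces the velocities $v'=V+|z|\sigma/2$ and $v'_*=V-|z|\sigma/2$, and $\theta$ denotes the angle between $\sigma$ and $z$. The collision operator is defined by

$$\int Q(f,f)\varphi\,dv=\frac12\iint|z|^\gamma\,\mathcal A\varphi(v,v_*)\,f(v)f(v_*)\,dv\,dv_*,\tag{2}$$

where, with $U(\sigma):=\varphi(v')+\varphi(v'_*)$,

$$\mathcal A\varphi=\int_{S^2}b(\theta)\{U(\sigma)-U(z/|z|)\}\,d\sigma\qquad\text{or}\qquad\mathcal A\varphi=\lambda\,\Delta_{S^2}U(z/|z|).$$

The first choice gives Boltzmann's operator. As usual, $b$ is supported in $(0,\pi/2]$ and the azimuth is integrated first. The second, with $\lambda>0$, gives Landau's operator. A *weak solution* is a distributional solution for which $\iint|z|^{2+\gamma}ff_*\,dv\,dv_*$ is locally integrable in $(t,x)$. It is *eternal* if it is defined for all $t\in\mathbb R$.

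A conjecture recorded in Villani (2002) expresses the irreversibility of the Boltzmann equation by asserting that its only nonnegative eternal solutions of finite energy are Maxwellian. It is usually discussed in the spatially homogeneous case. There, for Maxwellian molecules, Bobylev and Cercignani (2002) proved it when all moments are finite and showed that it fails for infinite energy. In the whole space, Bardos, Gamba, Golse and Levermore (2016) found many non-Maxwellian eternal solutions. These exist because the gas disperses and collisions die out.

In a box there is no dispersion, and one would expect the conjecture to hold. Indeed, the convergence rate of Desvillettes and Villani (2005) implies that an eternal solution is Maxwellian if it obeys their smoothness, decay and positivity bounds uniformly on $\mathbb R$. To our knowledge, the question has remained undecided in the absence of such bounds.

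1.2. *Statement of the results.* Put $k=2\pi/L$. We consider three cases.

(A) *Boltzmann without cutoff:* $-3<\gamma\le1$, $0<s<1$, $\gamma+2s>-2$, and $\theta^{2+2s}b(\theta)$ lies between two positive constants. This includes every potential $r^{-q}$ with $q>1$, for which $\gamma=1-4/q$ and $s=1/q$.

(B) *Landau:* $-3\le\gamma\le1$. Here we set $s=1$.

(C) *Cutoff Maxwellian molecules:* $\gamma=0$, $b$ is bounded, $\int b\,d\sigma=1$, and $k\le k_0$, where $k_0>0$ depends only on $b$.

Let $M(v)=(3/2\pi)^{3/2}e^{-3|v|^2/2}$ and $\mathbf n(x)=(\cos kx_3,\sin kx_3,0)$.

THEOREM 1. *In each of the cases* (A), (B), (C), *equation* (1) *has an eternal weak solution $f\ge0$ with the following properties.*

(i) *Every velocity moment of $f$ is bounded uniformly in $(t,x)$, and*

$$\int f\,dv=\int|v|^2f\,dv=1,\qquad\int vf\,dv=u(t)\,\mathbf n(x),\qquad u(0)=1/\sqrt2 .$$

(ii) *The entropy $H(t)=\int f\log f\,dv$ is independent of $x$ and satisfies $H(t)\le C(1+|t|)$. Moreover, $H(t)\le H(t_0)$ for almost every $t_0$ and all $t>t_0$.*

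(iii) *For every $x$, weakly and with all moments,*

$$f(t,x,\cdot)\to M\quad(t\to+\infty),\qquad f(t,x,\cdot)\to\delta_{\mathbf n(x)}\quad(t\to-\infty).$$

Replacing $f$ by $\rho c^{-3}f(ct,x,v/c)$ only multiplies $Q$ by a constant. So in (A) and (B) the theorem holds for every size of the box, every density and every energy.

THEOREM 2. *If $\gamma=0$ in case* (A) *or* (B), *the solution of Theorem* 1 *is classical. It is a $C^\infty$ function of $(t,x)$ with values in the Schwartz space $\mathcal S(\mathbb R^3)$, and it converges to $M$ in $\mathcal S$ as $t\to+\infty$.*

These theorems do not concern the spatially homogeneous conjecture, and they leave the case of hard spheres open.

Our solutions are invariant under screw motions. If $O_\alpha$ is the rotation of angle $\alpha$ about the third axis, we take

$$f(t,x,v)=g_t(O_{-kx_3}v).\tag{3}$$

Since $Q$ commutes with rotations, $x$ disappears from (1), which becomes

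$$\partial_tg+A\cdot\nabla_wg=Q(g,g),\qquad A(w)=kw_3\,(w_2,-w_1,0).\tag{4}$$

The Dirac mass at $e_1$ is a steady state of (4), and viscous heating makes it unstable.

The closest earlier constructions concern the uniform shear flow of Truesdell (1956). For Maxwellian molecules and small shear, it has self-similar solutions; see James, Nota and Velázquez (2019) and Duan and Liu (2021). These are eternal, but their bulk velocity is unbounded and their energy is infinite. Helical groups are used in Dayal and James (2010). Zeng and Feng (2026) derive a helical reduction of (1) which, unlike (4), retains a radial space variable.

We approximate $Q$ by the Boltzmann operator with the bounded kernel $\Phi_n(|z|)b_m(\theta)$, where $\Phi_n(r)=\min(r^\gamma,n)$. In (A), $b_m=b\,1_{\{\theta\ge1/(2m)\}}$. In (B), $b_m$ is the multiple of $1_{\{\theta\le1/m\}}$ with $\int b_m\theta^2d\sigma=4\lambda$. In (C), $b_m=b$. For a probability density $g$, let $P$ be its covariance matrix, $\Theta=\operatorname{tr}P$ and $H=\int g\log g$. The basic estimate says that the entropy is controlled by the present temperature, however cold the initial state was.

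THEOREM 3. *Let $n\ge3$ and $T>0$. Let $g$ solve* (4) *with the kernel $\Phi_nb_m$, starting from the Gaussian density with mean $\sqrt{1-1/n}\;e_1$ and covariance $I/(3n)$. If $m\ge m_0(n,T)$, then for $0\le t\le T$ and every $p\ge3$,*

$$\int|w|^{2p}g_t\,dw\le C_p,\qquad H(g_t)\le C\log\frac2{\Theta(t)},\tag{5}$$

*with constants independent of $n$, $m$ and $T$.*

To deduce Theorem 1, we show that $\Theta$ reaches $1/2$ after a time which is finite but diverges with $n$. We take this time as the origin and let $n\to\infty$. The estimate (5) prevents the limit from being a singular measure.

Section 2 contains the preliminaries and the proof of Theorem 3. Theorems 1 and 2 are proved in Section 3, and the lemmas in the Appendix.

## 2. Preliminaries and proof of Theorem 3.

Positive constants $c,C,N$ depend only on $Q$, $k$ and explicitly fixed parameters, never on $n,m,T$. We write $\langle w\rangle=(1+|w|^2)^{1/2}$, and $\mathcal A_m$ for the operator $\mathcal A$ built from $b_m$. In all cases $c\le\int b_m\theta^2d\sigma\le C$, so Taylor's formula gives

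$$|\mathcal A_m\varphi|\le C|z|^2\sup\{|D^2\varphi(w)|:|w|^2\le|v|^2+|v_*|^2\}.\tag{6}$$

For smooth $\varphi$, it also shows that $\mathcal A_m\varphi\to\mathcal A\varphi$ locally uniformly. In (A) and (B),

$$\Psi_m(\rho):=\int b_m\min(\rho^2\theta^2,1)\,d\sigma\ge c\min(\rho,m)^{2s}\qquad(\rho\ge1).\tag{7}$$

Fix $\theta$, and let a bar denote the azimuthal mean. Since $|v'-v_*|=|z|\cos(\theta/2)$ and $|v'-v|=|z|\sin(\theta/2)$, rotation invariance yields

$$\int\overline{F(v')}\,dv=\frac{\int F}{\cos^3(\theta/2)},\qquad\int\overline{F(v')}\,dv_*=\frac{\int F}{\sin^3(\theta/2)}.\tag{8}$$

We have $\Phi_n(\beta r)\le\beta\Phi_n(r)$ for $\beta\ge1$. So (8) gives the following form of the cancellation lemma of Alexandre, Desvillettes, Villani and Wennberg (2000):

$$\iint\Phi_nb_m\{F(v')-F(v)\}\,d\sigma\,dv\le Cn\int F\qquad(F\ge0).\tag{9}$$

Now let $g$ be as in Theorem 3. The flow of $A$ is $S_tw=O_{-ktw_3}w$, and we use the same symbol for its action on measures. It preserves $|w|$ and Lebesgue measure. Hence the Picard iteration for bounded kernels [Arkeryd (1972)], written along this flow, gives a unique global solution. It has unit mass, unit energy and locally bounded moments.

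By (8), $g$ is bounded locally in time, and dropping the gain term gives a Gaussian lower bound. This justifies the identity $H'=-D$, where

$$D=\frac14\iiint\Phi_nb_m\,(g'g'_*-gg_*)\log\frac{g'g'_*}{gg_*}\,d\sigma\,dv\,dv_* .$$

From $2g(g'-g)\le g'^2-g^2$ and (9) we get $\|g_t\|_2^2\le e^{Cnt}\|g_0\|_2^2$. In (A) and (B), we choose $m_0\ge n$ so large that

$$\|g_t\|_2^2\le m^{2s}\qquad(0\le t\le T,\ m\ge m_0).\tag{10}$$

By uniqueness, $g_t$ is invariant under $w\mapsto(w_1,-w_2,-w_3)$. Thus its mean is $u(t)e_1$, and $\Theta=1-u^2$. Since $|P_{23}|\le\Theta/2$,

$$u'=kP_{23},\qquad|\Theta'|\le k\Theta.\tag{11}$$

Gaussian densities minimize $H$ for a given covariance, and $P\le I$. Therefore

$$H\ge H_0(\Theta):=-\tfrac32\log(2\pi e\Theta/3),\qquad P\ge ce^{-2H}I.\tag{12}$$

As $H(g_0)=H_0(1/n)$, it follows that

$$\Theta(t)\ge1/n,\qquad\int_0^\infty D\,dt\le\tfrac32\log n.\tag{13}$$

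We need four lemmas. A *collision sphere* is a set of pairs $(v,v_*)$ with given $V$ and $|z|$.

LEMMA 1. *Let $\psi(v,v_*)$ have mean zero on each collision sphere, and let $\psi^*$ be the supremum of $|\psi|$ on that sphere. Then*

$$\Big|\iint\psi\,gg_*\Big|^2\le CD\iint(\psi^*)^2\,\Phi_n^{-1}\,gg_* .$$

The hypothesis holds for $\mathcal A_m\varphi$ multiplied by any function of $V$ and $|z|$.

LEMMA 2. *Put $J=\int_0^T\sqrt\Theta\,D\,dt$. For $p\ge3$, $\kappa>0$ and $t\le T$, one has $\int|w|^{2p}g_t\le C_{p,\kappa}\,e^{\kappa J}$.*

The next two lemmas concern cases (A) and (B), at a time when (10) holds and $\int|w|^4g\le K$.

LEMMA 3. *Put $h=\langle w\rangle^{-2}\sqrt g$ and $r=\min\{3/2,3/(3-2s)\}$. If $P\ge\eta I$, then*

$$\int\min(|\xi|,m)^{2s}|\hat h|^2d\xi+\|h\|_{2r}^2\le C(K/\eta)^N(1+D).$$

LEMMA 4. *One has $H\le C_1\log\{2K(1+D)/\Theta\}$.*

2.1. *Proof of Theorem* 3 *in cases* (A) *and* (B). Let $K=\sup_{t\le T}\int|w|^4g_t$, so that $1\le K<\infty$. We claim that

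$$H(t)\le C\log\{2K/\Theta(t)\}\qquad(0\le t\le T).\tag{14}$$

For $t\le1$, this follows from $H(t)\le H_0(1/n)$ and $\Theta(t)\le e^k/n$. For $t>1$, consider on $[t-1,t]$ the nonincreasing function

$$y(\tau)=H(\tau)/C_1-\log\{2Ke^k/\Theta(t)\}.$$

Lemma 4 and (11) give $C_1y'\le1-e^y$. If $y(t)\ge\log2$, then $(e^{-y})'\ge1/(2C_1)$ on the whole interval, and so $y(t)\le\log(2C_1)$. This proves (14).

Read (14) as $\Theta\le2Ke^{-H/C}$. Since $D\,dt=-dH$,

$$J\le\int_{H_0(1)}^\infty\min(1,2Ke^{-x/C})^{1/2}dx\le C\log(2K).$$

Lemma 2 now gives $K\le C_\kappa(2K)^{C\kappa}$. Choosing $\kappa$ small, we get $K\le C$ and $J\le C$. Then (5) follows from Lemma 2 and (14).

2.2. *Proof of Theorem* 3 *in case* (C). It suffices to prove the entropy bound, which gives $J\le C$ as above. Let $Q^+(\mu,\nu)$ be the law of $v'$ when $v,v_*$ are independent with laws $\mu,\nu$ and $\sigma$ has conditional density $b$. Then

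$$g_t=e^{-t}S_tg_0+\int_0^te^{-\tau}S_\tau Q^+(g_{t-\tau},g_{t-\tau})\,d\tau.\tag{15}$$

Iteration of (15) gives a sum of the type introduced by Wild (1951). It exhibits $g_t$ as the law of a velocity computed along a random collision tree, as in McKean (1966) and Gabetta and Regazzini (2008) for Kac's equation. We shall condition on the collisions nearest to the root.

*Step* 1: *the fourth moment.* Put $\tilde w=w-ue_1$ and $m_4=\int|\tilde w|^4g$. We have $|\tilde w\cdot A|=k|uw_2w_3|\le k|\tilde w|^2/2$ and $|u'|\le k\Theta$, so the drift contributes at most $6km_4$ to $m_4'$. By inequality (22) of the Appendix, applied in the frame of the mean, collisions contribute at most $C\Theta^2-c_2m_4$, where $c_2$ depends only on $b$. Hence

$$(m_4/\Theta^2)'\le C-(c_2-8k)\,m_4/\Theta^2 .$$

With $k_0=\min(c_2/16,2/3)$, we obtain $m_4\le C\Theta^2$ for all $t\ge0$.

*Step* 2: *a fixed fraction of the mass is spread out.* Put $\ell=\Theta(t)^{1/2}$. We claim that, for every Borel set $E$,

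$$g_t(E)\le1-c+C\ell^{-3}|E|.\tag{16}$$

For $t\le2$, use $g_t\ge e^{-2}S_tg_0$. For $t>2$, two applications of (15) give

$$g_t\ge e^{-2}\int_{t-1}^t\int_{t-2}^{t-1}S_{t-t_2}Q^+\big(S_{t_2-t_1}Q^+(g_{t_1},g_{t_1}),\,g_{t_2}\big)\,dt_1\,dt_2 .$$

By Step 1, (11) and the Paley–Zygmund inequality, with probability at least $c$ the pair colliding at $t_1$ has speeds at most $C$ and relative speed at least $c\ell$. Fix such a pair. The outcome lies on a sphere of radius at least $c\ell$, with bounded density relative to normalized area. The map $S_{t_2-t_1}$ is uniformly bi-Lipschitz on bounded sets. So the law $\mu$ of the velocity entering the second collision satisfies

$$\iint|v-\tilde v|^{-1}\mu(dv)\mu(d\tilde v)\le C/\ell.\tag{17}$$

Fix also the partner $v_*$ in the second collision. Then $v'=v_*+\rho\omega$, where $\rho=(v-v_*)\cdot\omega\ge|v-v_*|/\sqrt2$, and $\omega\in S^2$ has a bounded density given $v$. Thus the joint density $\pi(\omega,\rho)$ is at most $C\mu_\omega(\rho+v_*\cdot\omega)$, where $\mu_\omega$ is the density of the projection of $\mu$ on $\omega$.

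By Plancherel's theorem, $\int\|\mu_\omega\|_2^2\,d\omega$ is a constant multiple of the integral in (17); see Kaufman (1968). Hence $\iint\pi^2\,d\omega\,d\rho\le C/\ell$. Also, (17) shows that a ball of radius $\delta\ell$ has $\mu$-measure at most $C\sqrt\delta$. Consequently, for suitable constants, the event $\{\pi\le C/\ell,\ \rho\ge c\ell\}$ has probability at least $1/2$. On this event the density $\pi/\rho^2$ of $v'$ is at most $C\ell^{-3}$. Since $S_{t-t_2}$ preserves volume, averaging gives (16).

*Step* 3: *a quadratic recursion.* Define the nonincreasing function

$$\alpha(x)=\sup_{t\ge0}\int\big(g_t-e^x\Theta(t)^{-3/2}\big)_+dw\qquad(x\in\mathbb R).$$

By (16), $\alpha(+\infty)<1$.

Condition on the age $\tau$ and the angle $\theta$ of the last collision in (15). Split $g_{t-\tau}=g^1+g^2$ with $g^1=\min(g_{t-\tau},\beta)$. By (8), the pairs with at least one member drawn from $g^1$ produce a density at most $2\beta\sin^{-3}(\theta/2)$. The other pairs have mass $(\int g^2)^2$. Choose $\beta$ so that $2\beta\sin^{-3}(\theta/2)=e^x\Theta(t)^{-3/2}$. By (11) and $k\le2/3$,

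$$\beta\ge e^{x-Z}\,\Theta(t-\tau)^{-3/2},\qquad Z:=\log2-3\log\sin(\theta/2)+\tau .$$

Further, $S_tg_0\le e^t\Theta(t)^{-3/2}$, so the first term of (15) contributes only if $t>x$. By convexity,

$$\alpha(x)\le e^{-x}+\mathbb E\,[\alpha(x-Z)^2],$$

where $\tau$ is standard exponential and $\theta$ is independent of it, with the law induced by $b$. Note that $\mathbb Ee^{Z/2}<\infty$.

Letting $x\to\infty$ gives $\alpha(+\infty)\le\alpha(+\infty)^2$, so $\alpha(+\infty)=0$. Choose $x_1$ with $\alpha(x_1)\,\mathbb Ee^{Z/2}\le1/2$. Since $\alpha(y)^2\le\alpha(x_1)\alpha(y)+1_{\{y<x_1\}}$,

$$\alpha(x)\le Ce^{-x/2}+\alpha(x_1)\,\mathbb E\,\alpha(x-Z)\qquad(x\in\mathbb R).$$

Iteration yields $\alpha(x)\le2Ce^{-x/2}$. The set $\{\Theta^{3/2}g_t>2e^x\}$ has $g_t$-measure at most $2\alpha(x)$. Therefore

$$H(g_t)+\tfrac32\log\Theta(t)\le\log2+2\int_0^\infty\alpha(x)\,dx\le C,$$

and Theorem 3 is proved.

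## 3. Proofs of Theorems 1 and 2.

3.1. *Proof of Theorem* 1. Apply Theorem 3 with $T=n^3$ and an admissible $m=m(n)\ge n$. Test functions $\varphi$ will be smooth, with derivatives of polynomial growth.

*Step* 1: *the gas heats up.* For $\xi_1\perp\xi_2$, apply Lemma 1 to

$$\Phi_n\mathcal A_m\varphi,\qquad z_iz_j-\delta_{ij}|z|^2/3,\qquad V_3z_1z_3,\qquad e^{-i(\xi_1+\xi_2)\cdot v}-e^{-i(\xi_1\cdot v+\xi_2\cdot v_*)}.$$

The last function has mean zero on collision spheres because $|\xi_1+\xi_2|=|\xi_1-\xi_2|$. In each case $(\psi^*)^2/\Phi_n$ is bounded by a fixed polynomial. So (5) gives

$$\Big|\int Q\varphi\Big|+\Big|P-\frac\Theta3I\Big|+\Big|\int(w_1-u)w_3^2g\Big|+|\hat g(\xi_1+\xi_2)-\hat g(\xi_1)\hat g(\xi_2)|\le C\sqrt D,\tag{18}$$

where $Q$ is the approximate collision term and $C$ depends on $\varphi,\xi_1,\xi_2$.

As in Desvillettes and Villani (2005), we differentiate the stress. From $P_{23}'=-k\int w_1w_3^2g+\int Q\,w_2w_3$ we get

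$$|P_{23}'+ku\Theta/3|\le C\sqrt D.\tag{19}$$

Suppose $\Theta\le1/2$ on $[0,t]$, with $t\le n^3$. Then $u\ge1/\sqrt2$ there, and (13) and (19) give

$$kt/(5n)\le1+C\sqrt{t\log n}.$$

Hence $t\le Cn^2\log n$. For large $n$, the first time $\tau_n$ at which $\Theta=1/2$ is therefore at most $n^3/2$. By (11), $\tau_n\ge k^{-1}\log(n/2)$. The translates $g^n_t:=g_{\tau_n+t}$ thus satisfy (5) on intervals which exhaust $\mathbb R$.

*Step* 2: *compactness.* We have $\Theta^n(t)\ge e^{-k|t|}/2$, so the monotone functions $H(g^n_t)$ are locally uniformly bounded. By (18),

$$\Big|\int\varphi\,(g^n_{t_1}-g^n_{t_0})\Big|\le C(t_1-t_0)+C\{(t_1-t_0)(H(g^n_{t_0})-H(g^n_{t_1}))\}^{1/2}.\tag{20}$$

The theorems of Helly and Arzelà–Ascoli give a subsequence such that, for every $t$, $H(g_t^n)\to H_\infty(t)$ and $g^n_t$ converges weakly, with all moments. From now on $g_t$ denotes the limit. By lower semicontinuity it is a density, and

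$$H_0(\Theta(t))\le H(g_t)\le H_\infty(t)\le C\log\{2/\Theta(t)\}\le C(1+|t|).\tag{21}$$

Moreover, $u(0)=1/\sqrt2$, and $u(t)\ge1/\sqrt2$ for $t\le0$.

Consider (A) and (B). By Fatou's lemma, $D_\infty:=\liminf D^n$ is locally integrable. Fix $t$ with $D_\infty(t)<\infty$ and a subsequence realizing this lower limit. By (12), Lemma 3 applies with $\eta$ locally bounded below. As $m(n)\to\infty$, the functions $\langle w\rangle^{-2}\sqrt{g^n_t}$ are relatively compact in $L^2$. Their limit must be $h_t=\langle w\rangle^{-2}\sqrt{g_t}$, and

$$\|h_t\|^2_{H^s}\le C(t)(1+D_\infty(t))$$

with $C(t)$ locally bounded. This has two consequences.

First, by Sobolev's inequality, $\langle w\rangle^{-4}g$ belongs to $L^1_{\rm loc}(\mathbb R;L^{3/(3-2s)})$. Since $\gamma+2>-2s$, Hölder's inequality shows that $\iint|z|^{2+\gamma}\langle v\rangle^j\langle v_*\rangle^jgg_*$ is locally integrable in time for every $j$. In (C) this is obvious.

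Second, the $L^{2r}$ bound and the moments make $g^n_t\log g^n_t$ uniformly integrable and tight along the subsequence. So $H(g_t)=H_\infty(t)$ for almost every $t$, and (21) gives the monotonicity in (ii).

In (C), the limit satisfies (15) from any initial time $t_0$. Convexity and subadditivity of entropy give $H(Q^+(g,g))\le H(g)$. Hence $e^tH(g_t)\le e^{t_0}H(g_{t_0})+\int_{t_0}^te^\tau H(g_\tau)\,d\tau$, and monotonicity follows from Gronwall's lemma.

*Step* 3: *the equation.* Insert in the weak collision integral a continuous cutoff in $|z|$ at scale $\delta$. The part away from the diagonal converges, by (6), the moment bounds and the locally uniform convergence of $\mathcal A_m\varphi$. Since $4+\gamma\ge1$, Lemma 1 bounds the other part by $C\sqrt{\delta D^n}$. Its integral over a bounded time interval is $O(\sqrt\delta)$, uniformly in $n$. The corresponding part for $g$ tends to zero with $\delta$, by Step 2. Hence $g$ solves (4) weakly on $\mathbb R$.

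Define $f$ by (3). Given a test function $\varphi(t,x,v)$, put $\tilde\varphi(t,x,w)=\varphi(t,x,O_{kx_3}w)$. At $v=O_{kx_3}w$,

$$v\cdot\nabla_x\varphi=(O_{kx_3}w)\cdot\nabla_x\tilde\varphi+A\cdot\nabla_w\tilde\varphi .$$

The first term on the right has integral zero over $\mathbb T^3$, because $x\mapsto O_{kx_3}w$ is divergence free. So $f$ is a weak solution of (1), and (i) and (ii) hold.

*Step* 4: *the two limits.* Suppose that $t_j\to+\infty$ or $t_j\to-\infty$, and that $H_\infty$ has a finite limit in that direction. We show that $g_{t_j}\to M$.

By (20), a subsequence of the translates $g_{t_j+\cdot}$ converges on $[0,1]$ to a weakly continuous curve $\bar g$. By (21), its temperature is bounded below. Integrate (18) and (19) in time, and let first $n$ and then $j$ tend to infinity. The right-hand sides vanish, because $H_\infty(t_j)-H_\infty(t_j+1)\to0$.

Thus $\bar g$ satisfies $P=\Theta I/3$, and then (19) gives $u\Theta=0$. So each $\bar g_t$ has mean zero and covariance $I/3$. Its characteristic function $\chi$ satisfies $\chi(\xi_1+\xi_2)=\chi(\xi_1)\chi(\xi_2)$ whenever $\xi_1\perp\xi_2$. Split $\xi$ into two orthogonal vectors of equal length, and repeat this $d$ times. As in the central limit theorem,

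$$\chi(\xi)=\prod_{i=1}^{2^d}\{1-2^{-d}|\xi|^2/6+o(2^{-d})\}\to e^{-|\xi|^2/6}.$$

Hence $\bar g=M$, as claimed.

Since $H_\infty\ge H_0(1)$, this proves the limit at $+\infty$. Convergence to $M$ at $-\infty$ is impossible, because $u\ge1/\sqrt2$ there. So $H_\infty(t)\to+\infty$ as $t\to-\infty$, and (21) forces $\Theta(t)\to0$. Thus $g_t\to\delta_{e_1}$, which proves (iii).

3.2. *Proof of Theorem* 2. We use Fourier multipliers, following Morimoto, Ukai, Xu and Yang (2009). Fix $t_0\in\mathbb R$ and $a\ge0$. By (12) and (21), $P\ge\eta I$ on $[t_0,\infty)$ for some $\eta>0$. For $0<\delta\le1$, put

$$W(\xi)=\langle\xi\rangle^a\langle\delta\xi\rangle^{-a-4},\qquad\hat h=W\hat g,\qquad y=\int|\hat h|^2d\xi .$$

Constants may now depend on $t_0$ and $a$, but not on $\delta$. Since $|\partial_t\hat g|\le C\langle\xi\rangle^2$, we may differentiate $y$ under the integral.

Let $\xi^\pm=(\xi\pm|\xi|\sigma)/2$, with $\theta$ now the angle between $\xi$ and $\sigma$. The formula of Bobylev (1984) gives

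$$\hat Q(\xi)=\lim_{m\to\infty}\int b_m\{\hat g(\xi^+)\hat g(\xi^-)-\hat g(\xi)\}\,d\sigma,$$

and the convergence is dominated by $C|\xi|^2$. For fixed $m$, the inequality $2|XY|\le|X|^2+|Y|^2$ bounds the contribution to $y'$ by

$$\iint b_m\{W(\xi)^2|\hat g(\xi^+)|^2-|\hat h(\xi)|^2\}-\iint b_m\{1-|\hat g(\xi^-)|^2\}\,|\hat h(\xi)|^2 .$$

We have $W(\xi)\le\cos^{-a}(\theta/2)\,W(\xi^+)$, so (8) bounds the first integral by $Cy$. For the second, use (7) and inequality (23) of the Appendix. Letting $m\to\infty$, we find that collisions contribute at most $Cy-c\|h\|_{H^s}^2$.

The drift term is $kw_3\Omega g$, where $\Omega=w_1\partial_2-w_2\partial_1$ commutes with the radial multiplier $W$. We have $\int h\,w_3\Omega h=0$. The commutator of $W$ with $w_3$ is a multiplier of modulus $|\partial_3W|\le C\langle\xi\rangle^{-1}W$. So the drift contributes at most

$$C\|\Omega h\|_{H^{-1}}\|h\|_2\le C\|\langle w\rangle h\|_2^2 .$$

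Choose an even integer $N$ with $(N-1)s\ge a+2$. Interpolation of weighted Sobolev norms gives

$$\|\langle w\rangle h\|_2\le C\|h\|_{H^s}^{1-1/N}\,\|\langle w\rangle^Nh\|_{H^{-(N-1)s}}^{1/N}.$$

The last factor is bounded, because the moment bounds imply $|(1-\Delta)^{N/2}\hat h|\le C\langle\xi\rangle^a$. By Young's inequality,

$$y'\le C-c\|h\|^2_{H^s}\le C-c\,y^{N/(N-1)}.$$

Hence $y(t)\le C$ for $t\ge t_0+1$, whatever the value of $y(t_0)$.

Letting $\delta\to0$, we see that every Sobolev norm of $g_t$ is bounded on each half-line $[t_0+1,\infty)$. Together with the moments, this bounds $g_t$ in $\mathcal S$. By (6) and Leibniz's rule, $Q$ is a continuous quadratic map on $\mathcal S$, so (4) gives $g\in C^\infty(\mathbb R;\mathcal S)$. Finally, bounded subsets of $\mathcal S$ are relatively compact, so $g_t\to M$ in $\mathcal S$.

## APPENDIX

PROOF OF LEMMA 1. For a function $F$ on $S^2$ with spherical harmonic components $F_l$, the Funk–Hecke formula gives

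$$\mathcal E(F):=\iint b_m\{F(\sigma)-F(\sigma')\}^2d\sigma\,d\sigma'=2\sum_l\lambda_l\|F_l\|^2 .$$

Here $\lambda_l=\int b_m\{1-\mathsf P_l(\cos\theta)\}\,d\sigma$, and $\mathsf P_l$ is the Legendre polynomial. Laplace's integral bounds $|\mathsf P_l(\cos\theta)|$ by the mean over $\phi$ of $(1-\sin^2\theta\sin^2\phi)^{l/2}$. Hence $\lambda_l\ge c\Psi_m(\sqrt l)\ge c$ for $l\ge1$.

Take $F=\sqrt{gg_*}$ on each collision sphere. From $(X-Y)\log(X/Y)\ge4(\sqrt X-\sqrt Y)^2$ we get

$$D\ge\iint\Phi_n(\rho)\,\mathcal E(F)\,\rho^2d\rho\,dV .$$

On each sphere,

$$\Big|\int\psi F^2\Big|=\Big|\int\psi\,(F-F_0)(F+F_0)\Big|\le C\psi^*\,\mathcal E(F)^{1/2}\|F\|.$$

The Cauchy–Schwarz inequality in $(\rho,V)$ concludes the proof. $\square$

PROOF OF LEMMA 2. We combine an inequality of the type of Povzner (1962) with the use of $D$ at small relative velocities. The latter goes back to Villani (1998) and, for moments, to Carlen, Carvalho and Lu (2009).

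Put $a=|v|^2$ and $a_*=|v_*|^2$. Let $\varphi(v)=\phi(a)$, where $\phi''\ge0$ is nondecreasing and $\phi''(2x)\le2^p\phi''(x)$. Then

$$\mathcal A_m\varphi\le\phi''(a)\{C|v\times v_*|^2-c(a-a_*)^2\}\qquad(a\ge a_*).\tag{22}$$

Indeed, $|v'|^2=a-d+\zeta$ and $|v'_*|^2=a_*+d-\zeta$, where $d=(a-a_*)\sin^2(\theta/2)$. The term $\zeta$ has azimuthal mean zero, and $|\zeta|\le|v\times v_*|\sin\theta$. By Taylor's formula it costs at most $C\theta^2|v\times v_*|^2\phi''(2a)$. What remains is

$$-\int_0^d\{\phi'(a-y)-\phi'(a_*+y)\}\,dy\le-\tfrac18d\,(a-a_*)\,\phi''(a/2),$$

as one sees by keeping only $y\le d/2$. This proves (22).

For $R\ge1$, define $\phi=\phi_R$ by $\phi(0)=\phi'(0)=0$ and $\phi''(x)=\min(x^{p-2},x^p/R^2)$. Then $\phi(x)$ is comparable to $x^2\phi''(x)$, and $|D^2\varphi(v)|\le Ca\phi''(a)$. Put

$$y=\int\phi(a)\,g,\qquad G=\int\sqrt a\,\phi''(a)\,g .$$

Assume $\kappa<1$, and divide the collision integral into three regions. Each is a union of collision spheres.

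(a) *The region $a+a_*\le20$.* By Lemma 1, (6) and $4+\gamma\ge1$, it contributes at most

$$CR^{-2}\Theta^{1/4}\sqrt D\le\sqrt\Theta\,D+CR^{-2}.$$

(b) *The region $a+a_*>20$, $|z|\le\kappa\Theta$.* Here $a$ and $a_*$ are comparable. Lemma 1 and the Cauchy–Schwarz inequality bound the contribution by

$$C\sqrt{\kappa\Theta D}\int a\phi''(a)g\le C\{\kappa\Theta D\,G\,(1+y)\}^{1/2}.$$

(c) *The remaining region.* By symmetry, take $a>a_*$, so that $a>10$. Use (22) and $|v\times v_*|^2\le|z|^2a_*$. If $|z|\ge1$, then $|z|^2\Phi_n(|z|)\le C+Ca\Phi_n(|v|)$. If $\kappa\Theta<|z|<1$, then $|z|^2\Phi_n(|z|)\le1/(\kappa\Theta)$ and $|v_*|>2$, while $\int_{|v_*|>2}a_*g_*\le4\Theta$. In the negative term keep only $a>20$ and $a_*\le2$; the latter set has mass at least $1/2$. The contribution is at most

$$\int_{a>10}\phi''(a)\{C/\kappa+Ca\Phi_n(|v|)-ca^2\Phi_n(|v|)1_{\{a>20\}}\}\,g\le C_\kappa R^{-2}-c_1G .$$

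Here we used $a^2\Phi_n(|v|)\ge\sqrt a$ for $a\ge1$. The constant $c_1$ is independent of $\kappa$.

Now fix $t_1\le T$, and let $R$ vary according to $R'=-c_1/(4\sqrt R)$ and $R(t_1)=1$. Then $\int_{-\infty}^{t_1}R^{-2}dt\le C$. Since $p\ge3$,

$$-\partial_R\phi_R(x)\le2x\,\phi''(\min(x,R))\le2\sqrt{xR}\,\phi''(x).$$

So the variation of $R$ adds at most $c_1G/2$ to $y'$. The drift adds nothing, because $\varphi$ is radial. Applying Young's inequality in (b), we obtain

$$y'\le C_\kappa R^{-2}+\sqrt\Theta\,D+C\kappa\Theta D\,(1+y).$$

As $y(0)\le C$, Gronwall's lemma gives $y(t_1)\le(C_\kappa+J)e^{C\kappa J}$. Since $\kappa$ is arbitrary and $x^p\le C(1+\phi_1(x))$, the lemma follows. $\square$

PROOF OF LEMMA 3. We follow the localization argument of Alexandre, Desvillettes, Villani and Wennberg (2000). Their entropy hypothesis is replaced by a bound on $P$; compare Fernández-Real, Ros-Oton and Weidner (2025). We use their Fourier inequality: for a nonnegative integrable $\mu$ and a real $F\in L^2$,

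$$\iiint b_m\{F(v')-F(v)\}^2\mu(v_*)\ge c\int|\hat F(\xi)|^2\int b_m\{\hat\mu(0)-|\hat\mu(\xi^-)|\}\,d\sigma\,d\xi,$$

where $c$ is an absolute constant.

Put $R=4\sqrt{K/\eta}$ and $\delta=\sqrt\eta/4$. For $y\in\mathbb R^3$, let $\mu_y$ be the restriction of $g$ to $\{|w|\le R,\ |w-y|>2\delta\}$. We claim that, for $\mu=\mu_y$ and for $\mu=g$,

$$\int b_m\{\hat\mu(0)^2-|\hat\mu(\xi^-)|^2\}\,d\sigma\ge c(\eta/K)^N\Psi_m(|\xi|).\tag{23}$$

The proof uses only that $g$ is a probability density of unit energy with $\int|w|^4g\le K$ and $P\ge\eta I$.

The braces equal $\iint(1-\cos\xi^-\!\cdot z)\,\mu\mu_*$, so it suffices to treat $\mu_y$. In terms of the Bessel function $J_0$, the azimuthal mean of $1-\cos\xi^-\!\cdot z$ is at least

$$1-|J_0(\tfrac12|\xi\times z|\sin\theta)|\ge c\min(\theta^2|\xi\times z|^2,1)\ge cR^{-2}|\omega\times z|^2\min(\theta^2|\xi|^2,1),$$

where $\omega=\xi/|\xi|$. Let $\Gamma$ be the line of direction $\omega$ through the barycenter of $\mu_y$ (through the origin if $\mu_y=0$). Let $\Pi$ be a plane containing $\Gamma$ and $y$. Then

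$$\eta\le\int\operatorname{dist}(w,\Pi)^2g\le\int\operatorname{dist}(w,\Gamma)^2\mu_y+4\delta^2+4K/R^2 .$$

So the last integral is at least $\eta/2$, and $\mu_y$ has mass at least $\eta/(8R^2)$. Hence $\iint|\omega\times z|^2\mu_y\mu_{y*}\ge\eta^2/(8R^2)$, which proves (23).

Next, monotonicity of $D$ in the kernel, the inequality $X\log(X/Y)-X+Y\ge(\sqrt X-\sqrt Y)^2$ and (9) give

$$\iiint\Phi_1b_m\,g_*(\sqrt{g'}-\sqrt g)^2\le D+C .$$

Write $\langle w\rangle^{-2}=\sum_i\chi_i$, with at most $C(R/\delta)^3$ nonnegative terms and $|\nabla\chi_i|\le C/\delta$. Take $\chi_0$ supported in $\{|w|\ge R+1\}$ and each other $\chi_i$ in a ball $B(y_i,\delta)$. Set $y_0=0$.

For $v\in\operatorname{supp}\chi_i$ and $v_*\in\operatorname{supp}\mu_{y_i}$, we have $\delta\le|z|\le2R\langle v\rangle$. Thus $\chi_i(v)^2\le8R^3\delta^{-1}\Phi_1(|z|)$. Now write

$$\chi_i'\sqrt{g'}-\chi_i\sqrt g=\chi_i(\sqrt{g'}-\sqrt g)+(\chi_i'-\chi_i)\sqrt{g'},$$

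and note that $|\chi'_i-\chi_i|\le C\delta^{-1}\theta\,|v'-v_*|$. With (8), this gives

$$\iiint b_m(\chi_i'\sqrt{g'}-\chi_i\sqrt g)^2\mu_{y_i}(v_*)\le C(K/\eta)^N(1+D).$$

Apply the Fourier inequality, (23) and (7), and sum over $i$. This bounds the first term of the lemma by a number $B\ge1$ of the required form.

Finally, split $h=h_1+h_2$ by a smooth frequency cutoff at $|\xi|\sim m$. Sobolev's inequality gives $\|h_1\|_{2r}\le C\sqrt B$. Also $\|h_2\|_2\le C\sqrt B\,m^{-s}$, while (10) gives $\|h_2\|_4\le Cm^{s/2}$. So

$$\|h_2\|_3\le\|h_2\|_2^{1/3}\|h_2\|_4^{2/3}\le CB^{1/6}.$$

Since $2<2r\le3$, the proof is complete. $\square$

PROOF OF LEMMA 4. Put $Z=2K(1+D)/\Theta\ge2$. Under $gg_*$, we have $\mathbb E|z|^2=2\Theta$ and $\mathbb E|z|^4\le16K$. By the Paley–Zygmund and Markov inequalities, the event $E=\{1/Z\le|z|\le4Z\}$ has probability at least $Z^{-2}/8$. On $E$ we have $\Phi_n\ge cZ^{-3}$.

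Fix a unit vector $\omega$, a number $\beta>0$ and an integer $1\le l_0\le m^2$. The part of $F\in L^2(S^2)$ of degree less than $l_0$ is bounded pointwise by $l_0\|F\|$. For $l\ge l_0$, we have $\lambda_l\ge cl_0^s$ by (7). Hence

$$\int_{|\sigma\cdot\omega|\le\beta}F^2d\sigma\le C\beta l_0^2\|F\|^2+Cl_0^{-s}\mathcal E(F).$$

Taking $F=\sqrt{gg_*}$ and integrating over the collision spheres in $E$, we get

$$\mathbb P(E,\ |z\cdot\omega|\le\beta|z|)\le C\beta l_0^2+Cl_0^{-s}Z^4 .$$

Choose $l_0=\lceil Z^{N_1}\rceil$ and then $\beta=Z^{-N_2}$, with fixed exponents so large that the right-hand side is at most $Z^{-2}/16$.

If this $l_0$ exceeds $m^2$, Jensen's inequality and (10) give $H\le\log\|g\|_2^2\le C\log Z$, as required. Otherwise,

$$2\,\omega\cdot P\omega=\mathbb E(z\cdot\omega)^2\ge\beta^2Z^{-4}/16$$

for every $\omega$, and Lemma 3 gives $\|h\|_{2r}\le Z^N$. By Jensen's inequality,

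$$(r-1)H-4r\int g\log\langle w\rangle\le\log\int g^r\langle w\rangle^{-4r}=2r\log\|h\|_{2r}.$$

Since the energy is 1, we obtain $H\le C\log Z$ in this case too. $\square$

## REFERENCES

Alexandre, R., Desvillettes, L., Villani, C. and Wennberg, B. (2000). Entropy dissipation and long-range interactions. *Arch. Ration. Mech. Anal.* **152** 327–355.

Arkeryd, L. (1972). On the Boltzmann equation. I. Existence. *Arch. Ration. Mech. Anal.* **45** 1–16.

Bardos, C., Gamba, I. M., Golse, F. and Levermore, C. D. (2016). Global solutions of the Boltzmann equation over $\mathbb R^D$ near global Maxwellians with small mass. *Comm. Math. Phys.* **346** 435–467.

Bobylev, A. V. (1984). Exact solutions of the nonlinear Boltzmann equation and the theory of relaxation of a Maxwellian gas. *Teoret. Mat. Fiz.* **60** 280–310.

Bobylev, A. V. and Cercignani, C. (2002). Self-similar solutions of the Boltzmann equation and their applications. *J. Stat. Phys.* **106** 1039–1071.

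Carlen, E. A., Carvalho, M. C. and Lu, X. (2009). On strong convergence to equilibrium for the Boltzmann equation with soft potentials. *J. Stat. Phys.* **135** 681–736.

Dayal, K. and James, R. D. (2010). Nonequilibrium molecular dynamics for bulk materials and nanostructures. *J. Mech. Phys. Solids* **58** 145–163.

Desvillettes, L. and Villani, C. (2005). On the trend to global equilibrium for spatially inhomogeneous kinetic systems: The Boltzmann equation. *Invent. Math.* **159** 245–316.

Duan, R. and Liu, S. (2021). The Boltzmann equation for uniform shear flow. *Arch. Ration. Mech. Anal.* **242** 1947–2002.

Fernández-Real, X., Ros-Oton, X. and Weidner, M. (2025). Regularity for the Boltzmann equation conditional to pressure and moment bounds. *Comm. Math. Phys.* **406**.

Gabetta, E. and Regazzini, E. (2008). Central limit theorem for the solution of the Kac equation. *Ann. Appl. Probab.* **18** 2320–2336.

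James, R. D., Nota, A. and Velázquez, J. J. L. (2019). Self-similar profiles for homoenergetic solutions of the Boltzmann equation: Particle velocity distribution and entropy. *Arch. Ration. Mech. Anal.* **231** 787–843.

Kaufman, R. (1968). On Hausdorff dimension of projections. *Mathematika* **15** 153–155.

McKean, H. P. (1966). Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas. *Arch. Ration. Mech. Anal.* **21** 343–367.

Morimoto, Y., Ukai, S., Xu, C.-J. and Yang, T. (2009). Regularity of solutions to the spatially homogeneous Boltzmann equation without angular cutoff. *Discrete Contin. Dyn. Syst.* **24** 187–212.

Povzner, A. Ya. (1962). On the Boltzmann equation in the kinetic theory of gases. *Mat. Sb.* **58** 65–86.

Truesdell, C. (1956). On the pressures and the flux of energy in a gas according to Maxwell's kinetic theory, II. *J. Rational Mech. Anal.* **5** 55–128.

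Villani, C. (1998). On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations. *Arch. Ration. Mech. Anal.* **143** 273–307.

Villani, C. (2002). A review of mathematical topics in collisional kinetic theory. In *Handbook of Mathematical Fluid Dynamics* **I** 71–305. North-Holland, Amsterdam.

Wild, E. (1951). On Boltzmann's equation in the kinetic theory of gases. *Proc. Cambridge Philos. Soc.* **47** 602–609.

Zeng, Q. and Feng, F. (2026). Kinetic reduction and hydrodynamics under time-dependent helical symmetry. arXiv:2610.10605.
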